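\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\diamond$}}{\end{proof}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\val}{val}

\title{Blocking the chromatic number via vertex deletions:\\ a counterexample to the Erd\H{o}s--Lov\'asz Tihany conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study graphs in which the deletion of any small set of vertices lowers the chromatic number as much as possible. For every $s$, we construct connected non-complete graphs $G$ such that $\chi(G-X)=\chi(G)-\chi(G[X])$ whenever $\chi(G[X])\le s$. This disproves the double-critical graph conjecture. It also disproves the Erd\H{o}s--Lov\'asz Tihany conjecture for every pair $(s,t)$ with $s\ge2$ and $t$ large in terms of $s$. The same construction shows that recognising vertex-critical, edge-critical and double-critical graphs is $\Theta_2^p$-complete, as is deciding whether every edge contraction lowers the chromatic number.
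\end{abstract}

\section{Introduction}

This paper is about graphs whose chromatic number can be lowered at every edge. A connected graph $G$ is \emph{double-critical} if $\chi(G-\{u,v\})=\chi(G)-2$ for every edge $uv$. Complete graphs have this property, and we ask whether any other graph does. The question belongs to the study of \emph{blocker problems}, where a graph parameter is to be lowered by a prescribed amount with few deletions or contractions (see \cite{BBPR,DPPR,Galby,GMR,PPR}).

Work on blockers mostly asks whether \emph{some} choice of vertices or edges succeeds. For instance, Galby, Mann and Ries \cite{GMR} classified, for every graph $H$, the complexity of deciding whether some edge contraction lowers the total domination number of an $H$-free graph. Paulusma, Picouleau and Ries \cite{PPR} obtained such a classification for the chromatic number. One motivation for these problems is that blockers carry information about the structure of a graph. The strongest information should be available when \emph{every} choice succeeds. For the chromatic number, this expectation was made precise in 1966 by what is now called the Erd\H{o}s--Lov\'asz Tihany conjecture.

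\begin{conjecture}[\cite{Erdos}]\label{conj}
Let $s,t\ge2$ and let $G$ be a graph with $\omega(G)<\chi(G)=s+t-1$. Then there is a set $X\subseteq V(G)$ with $\chi(G[X])\ge s$ and $\chi(G-X)\ge t$.
\end{conjecture}

The case $s=2$ is the \emph{double-critical graph conjecture}: every double-critical graph is complete. We refer to \cite{Song} for a survey and to \cite{KPT} for properties that a counterexample must have. The principal positive results are the following.

\begin{theorem}[\cite{BKPS,BJ,KoS,Mozhan,St1,St2}]\label{thm:known}
Conjecture~\ref{conj} holds if $(s,t)$ is one of $(2,2)$, $(2,3)$, $(2,4)$, $(3,3)$, $(3,4)$ and $(3,5)$. It holds for all $s$ and $t$ if $G$ is a line graph, a quasi-line graph or a graph with independence number two.
\end{theorem}

To our knowledge, the conjecture was open for all other pairs with $s\le t$. Every set $X\subseteq V(G)$ satisfies
\begin{equation}\label{eq:trivial}
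\chi(G-X)\ \ge\ \chi(G)-\chi(G[X]),
\end{equation}
and we call $X$ \emph{tight} if equality holds. We can now state the main theorem.

\begin{theorem}\label{thm:main}
For every $s\ge2$ and every sufficiently large $k$, there is a connected graph $G$ with $\omega(G)<\chi(G)=k$ in which every set $X$ with $\chi(G[X])\le s$ is tight. In particular, non-complete double-critical graphs exist, and Conjecture~\ref{conj} fails for every $s\ge2$ and all sufficiently large $t$.
\end{theorem}

If Conjecture~\ref{conj} were true, the last variant of the following problem would be trivial. Here $G/e$ is the graph obtained by contracting the edge $e$.

\begin{center}
\fbox{\begin{minipage}{.94\textwidth}
\textsc{Criticality}($\chi$), in four variants\\[2pt]
\begin{tabular}{rl}
\textit{Instance:}& A connected graph $G$.\\
\textit{Question:}& (a) Is $\chi(G-v)<\chi(G)$ for every vertex $v$?\\
& (b) Is $\chi(G-e)<\chi(G)$ for every edge $e$?\\
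& (c) Is $\chi(G/e)<\chi(G)$ for every edge $e$?\\
& (d) Is $G$ double-critical?
\end{tabular}
\end{minipage}}
\end{center}

If one also requires $\chi(G)=4$, then (a) is $\mathsf{DP}$-complete by a theorem of Cai and Meyer \cite{CM}, and (b) is $\mathsf{DP}$-complete by a theorem of Burjons et al.\ \cite{BFHKW}. When the value is not prescribed, the natural upper bound is $\Theta_2^p$, the class of problems solvable in polynomial time with non-adaptive queries to an $\mathsf{NP}$ oracle. Completeness for this class is known for vertex-criticality with respect to the vertex cover number \cite{BFHKW} and for several stability problems \cite{FHR}; see also \cite{Spakowski}. As far as we know, it was open for each of the four variants above.

\begin{theorem}\label{thm:hard}
All four variants of \textsc{Criticality}($\chi$) are $\Theta_2^p$-complete. Moreover, computing the chromatic number is $\mathsf{NP}$-hard on double-critical graphs.
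\end{theorem}

The chromatic number of our graphs is determined by the number of \emph{agents} that can be served simultaneously in an allocation problem. Gadgets force every large set of served agents to spell out a computation. This computation names a few requests, checks that they compete for too few resources, and admits one extra agent for each agent lost in that competition. The shortage can therefore be moved to any small set of vertices at no cost, and deleting these vertices removes it. This must also work for the vertices of the gadgets that enforce the computation. No circularity arises, because the gadgets express only a fixed notion of consistency, which does not depend on the computation.

Several ingredients are borrowed. Simulating colour lists by a clique is standard, and our agents are partial assignments as in \cite{FGLSS}. Letting a solution name the constraint that it violates goes back at least to Papadimitriou and Wolfe \cite{PW}. We use polynomials to obtain small intersections as in \cite{KS}.

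Section~\ref{sec:prelim} introduces allocation systems. Section~\ref{sec:construction} gives the construction and Section~\ref{sec:feasible} analyses it. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:proof} and Theorem~\ref{thm:hard} in Section~\ref{sec:hard}. Open questions are collected in Section~\ref{sec:conclusion}.

\section{Preliminaries}\label{sec:prelim}

All graphs are finite and simple. We write $\omega(G)$ for the clique number of $G$, $\chi(X)$ for $\chi(G[X])$, and $[n]$ for $\{1,\dots,n\}$. The \emph{join} of vertex-disjoint graphs is obtained by adding all edges between them. The chromatic number of a join is the sum of the chromatic numbers of its parts. Hence a set is tight in a join if and only if its intersection with each part is tight in that part.

An \emph{allocation system} $\Sigma$ consists of finite sets $A$ of \emph{agents}, $U$ of \emph{requests} and $R$ of \emph{resources}. Each request $u$ has an \emph{owner} $\lambda(u)\in A$ and a \emph{list} $L(u)\subseteq R$. Distinct requests with the same owner must have disjoint lists. An agent may own no request.

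A set of requests is \emph{matchable} if their lists have a system of distinct representatives. A set $I\subseteq A$ is \emph{feasible} if $\lambda^{-1}(I)$ is matchable, and $\nu(\Sigma)$ is the largest size of a feasible set. The graph $G(\Sigma)$ has vertex set $U\cup R$ and the following edges:
\begin{itemize}
\item any two resources are adjacent;
\item two requests are adjacent if and only if their owners differ;
\item a request $u$ and a resource $c$ are adjacent if and only if $c\notin L(u)$.
\end{itemize}

\begin{lemma}\label{lem:chi}
$\chi(G(\Sigma))=|R|+|A|-\nu(\Sigma)$.
\end{lemma}

\begin{proof}
Let $I$ be feasible. Give each resource its own colour, and give each request owned by $I$ the colour of its representative. Use one further colour for the requests of each agent outside $I$. This is a proper colouring with at most $|R|+|A|-|I|$ colours.

Conversely, consider a colouring with $k$ non-empty classes. Exactly $|R|$ classes contain a resource. The requests in the class of a resource $c$ have the same owner and all list $c$, so there is at most one of them. Each of the other $k-|R|$ classes consists of requests of a single agent. The agents that own no request in these other classes therefore form a feasible set, of size at least $|A|-(k-|R|)$.
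\end{proof}

Let $G=G(\Sigma)$ and $X\subseteq U\cup R$. The system $\Sigma-X$ is obtained by deleting the requests and resources in $X$ and keeping all agents. The system $\Sigma[X]$ has requests $X\cap U$, resources $X\cap R$, lists $L(u)\cap X$ and agents $\lambda(X\cap U)$. The graphs of these systems are $G-X$ and $G[X]$. We put
\[
\delta(X)=|\lambda(X\cap U)|-\nu(\Sigma[X]).
\]

\begin{observation}\label{obs:tight}
The set $X$ is tight if and only if $\nu(\Sigma-X)\ge\nu(\Sigma)+\delta(X)$.
\end{observation}

Indeed, Lemma~\ref{lem:chi} gives $\chi(X)=|X\cap R|+\delta(X)$ and $\chi(G)-\chi(G-X)=|X\cap R|+\nu(\Sigma-X)-\nu(\Sigma)$, so the statement follows from \eqref{eq:trivial}.

\begin{lemma}\label{lem:small}
If every set of at most $s(s+2)$ vertices of $G(\Sigma)$ is tight, then so is every set $X$ with $\chi(X)\le s$.
\end{lemma}

\begin{proof}
The set $X$ contains at most $s$ resources, and its requests have at most $s$ owners. Two requests of $X$ with the same owner and the same set $L(u)\cap X$ are non-adjacent and have the same neighbours in $X$. Deleting one of them does not change $\chi(X)$. Let $X'$ be obtained by making such deletions for as long as possible.

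For a fixed owner, the sets $L(u)\cap X$ with $u\in X'$ are distinct and pairwise disjoint, so there are at most $s+1$ of them. Thus $|X'|\le s+s(s+1)$, and $X'$ is tight. Hence $\chi(G-X)\le\chi(G-X')=\chi(G)-\chi(X)$.
\end{proof}

\section{The construction}\label{sec:construction}

Fix an integer $d\ge2$. Our aim is a system in which every set of at most $d$ vertices is tight. A \emph{constant} is a number that depends only on $d$.

\subsection{The gadget}

\begin{lemma}\label{lem:gadget}
There are constants $q>(d+1)^2$, $r>10dq$ and $N=r^4$, a set $R_0$ of size $r^2$, and subsets $P_1,\dots,P_q,D_1,\dots,D_N$ of $R_0$ with the following properties.
\begin{itemize}
\item[(i)] The sets $P_1,\dots,P_q$ have no system of distinct representatives.
\item[(ii)] Every family consisting of at most $q-1$ of the sets $P_j$ and at most $r-1$ of the sets $D_i$ has a system of distinct representatives.
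\item[(iii)] Each of the $q+N$ sets has more than $4d$ elements, and any two of them share at most three.
\item[(iv)] Each element of $R_0$ lies in $r^3$ of the sets $D_i$, and any two distinct elements lie together in at most $r^2$ of them.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h\ge(d+1)^2$ be a prime, and note that $h>4d$. The affine plane of order $h$ has $h^2$ points and $h^2+h$ lines, so its lines have no system of distinct representatives. Let $P_1,\dots,P_q$ be a minimal family of lines without such a system. Every line has $h$ points, so $q>h$.

Choose a prime $r>\max\{h^2,10dq\}$ and let $R_0=\F_r\times\F_r$. Identify the points of the affine plane with $h^2$ elements of the column $\{0\}\times\F_r$. Let $D_1,\dots,D_N$ be the graphs of the polynomials over $\F_r$ of degree at most three. Property (i) holds by definition. Properties (iii) and (iv) follow from polynomial interpolation and the facts that two lines share at most one point and that each $D_i$ meets the column once.

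For (ii), the chosen sets $P_j$ have distinct representatives in the column, by minimality. Each $D_i$ has $r-1$ elements outside the column, so the chosen sets $D_i$ can be represented there greedily.
\end{proof}

\subsection{The universal system}

Put $M=N+d$. \emph{Variables} are named by positive integers. We reserve the first few integers for the following variables:
\[
y,\qquad \pi_{j,\ell}\ \ (j\in[d],\ \ell\in[9]),\qquad w_i,\,z_i\ \ (i\in[N]),\qquad \varepsilon_i\ \ (i\in[M+1]).
\]
Let $p$ be a prime larger than all these integers, so that $p>N$, and let $\F=\F_p$. We identify integers with their residues. The prime $p$ will be chosen at the end of this section.

An \emph{agent} is a vector
\[
a=(n,\ x_1,\alpha_1,\ x_2,\alpha_2,\ x_3,\alpha_3,\ x_4,\alpha_4)\in\F^9 .
\]
We write $a[\ell]$ for its $\ell$th coordinate. We call $n$ the \emph{slot} of $a$, and say that $a$ \emph{asserts} $x_i\mapsto\alpha_i$ for each $i\in[4]$. This is to be read as ``the variable $x_i$ has value $\alpha_i$''. When we specify an agent by fewer than four assertions, the last one is repeated. For $i\in[N]$ and $\alpha\in\F$, the \emph{data agent} $b(i,\alpha)$ has slot $i$ and asserts $w_i\mapsto1$ and $z_i\mapsto\alpha$.

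Assertions $x\mapsto\alpha$ and $x\mapsto\alpha'$ with $\alpha\ne\alpha'$ \emph{contradict} each other. Two agents \emph{clash} if an assertion of one contradicts an assertion of the other. An assertion is \emph{confirmed} in a set $I$ of agents if at least $d+1$ members of $I$ make it. The set $I$ is \emph{bad} if at least one of the following holds.
\begin{itemize}
\item[(B1)] $I$ contains $d+1$ disjoint pairs of clashing agents.
\item[(B2)] Some $a\in I$ makes an assertion that contradicts a confirmed one, and for each $j\in[d]$ there is a confirmed assertion of the form $\pi_{j,\ell}\mapsto\alpha$ with $\alpha\ne a[\ell]$.
\end{itemize}
Informally, up to $d$ agents may make false assertions, provided that they are named by the $d$ \emph{pointers} $\pi_j=(\pi_{j,1},\dots,\pi_{j,9})$. Every superset of a bad set is bad, and every bad set has a bad subset of size at most $(d+1)^2+1\le q$.

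Consider a vector $g=(\kappa,a_1,\dots,a_q)\in\F\times(\F^9)^q$. Let $f_g$ be the polynomial of degree at most $9q$ whose coefficients are the $9q+1$ coordinates of $g$, with constant term $\kappa$. We call $g$ a \emph{name} if $\{a_1,\dots,a_q\}$ is bad and the agents
\[
a_1,\dots,a_q,\ b(1,f_g(1)),\dots,b(N,f_g(N))
\]
are pairwise distinct. For each name $g$ we create a \emph{gadget}, also denoted by $g$. It has its own copy $R_g$ of $R_0$ as resources, and the following requests:
\begin{itemize}
\item for each $j\in[q]$, a \emph{port request} with owner $a_j$, whose list is the copy of $P_j$;
\item for each $i\in[N]$, a \emph{data request in position $i$} with owner $b(i,f_g(i))$, whose list is the copy of $D_i$.
\end{itemize}
An agent owns at most one request in each gadget. Hence the gadgets together form an allocation system $\Sigma^*$ with agent set $\F^9$. It depends only on $d$ and $p$.

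\begin{observation}\label{obs:bad}
Every bad set of at least $q$ agents contains the owners of all port requests of some gadget. In particular, it is not feasible, even after data requests have been deleted.
\end{observation}

Indeed, such a set has a bad subset $\{a_1,\dots,a_q\}$ of size $q$. For each $j$, the equation $a_j=b(i,f_g(i))$ determines first $i$ and then $\kappa$. As $p>q$, some choice of $\kappa$ gives a name. The second statement follows from Lemma~\ref{lem:gadget}(i).

\begin{observation}\label{obs:overlap}
Let $g\ne g'$ be gadgets. At most $9q$ agents own a data request in both. Consequently, at most $10q$ data requests of $g$ have an owner that also owns a request of $g'$.
\end{observation}

Indeed, the distinct polynomials $f_g$ and $f_{g'}$ agree in at most $9q$ points, and $g'$ has $q$ port requests.

\subsection{Plans and programs}

A \emph{plan} is a pair $(W_0,W_1)$ of sets of requests of $\Sigma^*$ such that $|W_0|\le d$ and $W_1$ consists of data requests in pairwise distinct positions. We write $W=W_0\cup W_1$, and also refer to the plan as $W$. Its \emph{value} $\val(W)$ is the largest size of a set $I\subseteq\lambda(W)$ for which $W\cap\lambda^{-1}(I)$ is matchable. Thus $0\le\val(W)\le M$.

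Let $\sigma$ assign values in $\F$ to variables, including all reserved ones. We regard $\sigma(\pi_j)$ as a vector in $\F^9$. We say that $\sigma$ \emph{describes $W$ with bonus $\beta\in\{0,1\}$} if the following hold.
\begin{itemize}
\item[(D1)] $\{\sigma(\pi_1),\dots,\sigma(\pi_d)\}\cup\{\mathbf 0\}=\lambda(W_0)\cup\{\mathbf 0\}$.
\item[(D2)] For $i\in[N]$, we have $\sigma(w_i)=1$ if and only if $W_1$ contains a request in position $i$. In that case the owner of this request is $b(i,\sigma(z_i))$.
\item[(D3)] For $i\in[M+1]$, we have $\sigma(\varepsilon_i)=1$ if and only if $i\le M-\val(W)+\beta$.
\end{itemize}
For either bonus, every plan is described by some assignment. Bonus $1$ is needed only in Section~\ref{sec:hard}.

A \emph{gate} consists of one, two or three variables other than $y$, together with a set of \emph{allowed} assignments to them. A \emph{program} is a finite set of gates in which every reserved variable other than $y$ occurs. Its further variables are numbered consecutively after the reserved ones. A \emph{solution} is an assignment to $y$ and to the variables of the program that is allowed by every gate. Note that the value of $y$ in a solution can be changed freely.

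\begin{lemma}\label{lem:program}
There is a program, whose number of gates is a constant independent of $p$, such that every solution describes some plan with bonus $0$, and every plan is described with bonus $0$ by some solution.
\end{lemma}

\begin{proof}
Call a condition on a tuple of field elements \emph{simple} if it is a Boolean combination of polynomial equations with integer coefficients that does not depend on $p$.

Whether $q$ given agents form a bad set depends only on which of their coordinates equal one another or equal one of the integers $\pi_{j,\ell}$. So this condition is simple. Each coordinate of the owner of a given request of $g$ is a fixed integer or a fixed integer linear form in the coordinates of $g$. Hence being a name is a simple condition, and so is the equality of two owners.

A plan is specified by a \emph{shape} and at most $M$ names, one for each listed request. The shape records the number of requests in $W_0$ and in $W_1$, and which of the $q+N$ requests of its gadget each of them is. The number of shapes is constant. For a fixed shape, $\val(W)$ is determined by which names are equal and which owners are equal. Therefore (D1)--(D3) are simple conditions on the names and the values of the reserved variables.

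Taking the disjunction over all shapes, we obtain one simple condition on the reserved variables other than $y$ and on $M(9q+1)$ further variables. It can be satisfied by a choice of the further variables exactly when the reserved ones describe a plan with bonus $0$.

We evaluate this condition step by step. For each integer, arithmetic operation, equality test and Boolean connective, we introduce a new variable for the result and a gate that forces the result to be correct. Truth values are represented by $0$ and $1$. One more gate requires the final result to be $1$. If a reserved variable other than $y$ has not occurred, we add a gate that allows all of its values.
\end{proof}

Let $\Pi$ be a program with $m$ gates, and put
\[
\mu=N+3d+1,\qquad \nu_0=\mu m+M .
\]
The slots $1,\dots,N$ belong to the data agents. We give $\mu$ slots to each gate, numbered consecutively from $N+M+2$ onwards. The set $A\subseteq\F^9$ consists of the following agents:
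\begin{itemize}
\item all data agents $b(i,\alpha)$;
\item for each $i\in[M+1]$ and $\alpha\in\F$, the \emph{filler agent} with slot $N+i$ that asserts $\varepsilon_i\mapsto1$ and $y\mapsto\alpha$;
\item for each gate, each of its slots, each of its allowed assignments and each $\alpha\in\F$, the \emph{gate agent} with that slot that asserts the assignment, in increasing order of the variables, and then $y\mapsto\alpha$.
\end{itemize}
We choose the prime $p$ larger than all integers used as variables or slots. This is possible whenever $m$ is bounded independently of $p$, as it is in Lemma~\ref{lem:program}, and we may then take $p=O(m)$. Note that $\mathbf 0\notin A$, and that two distinct agents of $A$ with the same slot clash.

Finally, the system $\Sigma(\Pi)$ has agent set $A$, all resources of $\Sigma^*$, and those requests of $\Sigma^*$ whose owner lies in $A$. In particular, it contains every data request.

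\section{Feasible sets}\label{sec:feasible}

In this section, $\Pi$ is a program, $\Sigma=\Sigma(\Pi)$ and $G=G(\Sigma)$. Let $\sigma$ be a solution. An agent of $A$ is \emph{truthful} if all its assertions hold in $\sigma$. Let $T(\sigma)$ be the set of truthful gate agents and truthful filler agents. Let $S(\sigma)$ consist of all truthful agents together with those of the vectors $\sigma(\pi_1),\dots,\sigma(\pi_d)$ that lie in $A$.

Each slot of a gate has exactly one truthful agent. Hence, if $\sigma$ describes a plan $W$ with bonus $\beta$, then (D1)--(D3) give
\begin{equation}\label{eq:support}
S(\sigma)=T(\sigma)\cup\bigl(A\cap\lambda(W)\bigr)\qquad\text{and}\qquad |T(\sigma)|=\nu_0+\beta-\val(W).
\end{equation}

\begin{observation}\label{obs:notbad}
For every solution $\sigma$, the set $S(\sigma)$ is not bad.
\end{observation}

Indeed, at most $d$ members of $S(\sigma)$ are untruthful. Every clashing pair contains one of them, so (B1) fails. Every confirmed assertion is made by a truthful agent, and so holds in $\sigma$. An agent $a$ as in (B2) would therefore be untruthful and different from every $\sigma(\pi_j)$, which is impossible.

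\medskip
The next lemma is a converse for large sets. It will give the upper bound on $\nu(\Sigma)$.

\begin{lemma}\label{lem:upper}
If $I\subseteq A$ is not bad and $|I|>\nu_0$, then $I\subseteq S(\sigma)$ for some solution $\sigma$.
\end{lemma}

\begin{proof}
Remove from $I$ a maximal collection of disjoint clashing pairs, and let $I_0$ be the set that remains. No two agents of $I_0$ clash, so they have distinct slots. Since (B1) fails, $|I_0|\ge\nu_0+1-2d$. There are $\nu_0+N+1$ slots in all, so $I_0$ misses at most $N+2d$ of them. Hence $I_0$ contains at least $\mu-(N+2d)=d+1$ agents of every gate.

These gate agents assert a value for every variable, including $y$, and their assertions agree. They therefore define a solution $\sigma$, and the assertion $x\mapsto\sigma(x)$ is confirmed in $I$ for every variable $x$. If some $a\in I$ were untruthful and different from every $\sigma(\pi_j)$, then (B2) would hold. Thus $I\subseteq S(\sigma)$.
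\end{proof}

We now show that the shortage of resources can be placed on any small set of vertices.

\begin{lemma}\label{lem:lower}
For every $X\subseteq V(G)$ with $|X|\le d$, there is a plan $W$, empty if $X$ is empty, with the following property. If some solution describes $W$ with bonus $\beta$, then
\[
\nu(\Sigma-X)\ \ge\ \nu_0+\beta+\delta(X).
\]
\end{lemma}

\begin{proof}
Let $W_0$ be the set of requests in $X$, and let $Q=\lambda(W_0)$. Call a gadget \emph{active} if it has a request or a resource in $X$. There are at most $d$ active gadgets.

Let $g$ be active. The set $Z_g$ of requests of $g$ with owner in $Q$ has at most $d$ members. For each $v\in Z_g\setminus X$, choose a resource $\rho(v)\in L(v)\setminus X$ that lies in the list of no other member of $Z_g$. This is possible by Lemma~\ref{lem:gadget}(iii), since at most $d+3(d-1)$ resources are excluded. Put
\[
B_g=(X\cap R_g)\cup\{\rho(v):v\in Z_g\setminus X\},
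\]
so that $|B_g|\le2d$. Let $Y$ be the union of the sets $R_g\setminus B_g$ over all active gadgets $g$. Then $|Y|\le dr^2$.

\begin{claim}\label{cl:choice}
For each active $g$ and each $c\in R_g\setminus B_g$, we can choose a data request $u_c$ of $g$ so that
\begin{itemize}
\item[(i)] $c\in L(u_c)\subseteq R_g\setminus B_g$;
\item[(ii)] the owner of $u_c$ is not in $Q$ and owns no request in any other active gadget;
\item[(iii)] the requests $u_c$ with $c\in Y$ have pairwise distinct positions.
\end{itemize}
\end{claim}

\begin{claimproof}
We choose the requests one at a time. By Lemma~\ref{lem:gadget}(iv), there are $r^3$ data requests of $g$ that list $c$, and at most $2dr^2$ of them list a member of $B_g$. By Observation~\ref{obs:overlap}, condition (ii) excludes at most $d+10q(d-1)<r$ requests. Condition (iii) excludes at most $dr^2$. Since $3dr^2+r<r^3$, a choice remains.
\end{claimproof}

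Let $W_1=\{u_c:c\in Y\}$. Then $W=W_0\cup W_1$ is a plan. Moreover, $\lambda(W)\subseteq A$ and $|\lambda(W)|=|Y|+|Q|$.

\begin{claim}\label{cl:value}
$\val(W)\le|Y|+\nu(\Sigma[X])$.
\end{claim}

\begin{claimproof}
Let $I\subseteq\lambda(W)$, and suppose that distinct representatives have been chosen for the requests in $W\cap\lambda^{-1}(I)$. At most $|Y|$ agents of $I$ receive a resource in $Y$. Let $I'$ be the set of the other agents of $I$. Every request in $W_1$ has its list inside $Y$, so $I'\subseteq Q$.

No request in $W_0$ lists one of the resources $\rho(v)$. Hence the lists of these requests lie inside $Y\cup X$, and all requests of $W_0$ owned by $I'$ are represented by resources in $X$. Thus $I'$ is feasible in $\Sigma[X]$, and $|I|\le|Y|+\nu(\Sigma[X])$.
\end{claimproof}

Now let $\sigma$ be a solution that describes $W$ with bonus $\beta$. At most $dq$ agents of $A$ own a port request in an active gadget, and each of them asserts at most one value for $y$. As $p>dq$, we may change $\sigma(y)$ so that it differs from all these values. Every agent of $T(\sigma)$ asserts $y\mapsto\sigma(y)$, and none is a data agent. Therefore no agent of $T(\sigma)$ owns a request in an active gadget. In particular, $T(\sigma)$ is disjoint from $\lambda(W)$. By \eqref{eq:support} and Claim~\ref{cl:value},
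\[
|S(\sigma)|=\nu_0+\beta-\val(W)+|Y|+|Q|\ \ge\ \nu_0+\beta+|Q|-\nu(\Sigma[X])=\nu_0+\beta+\delta(X).
\]
The following claim therefore proves the lemma.

\begin{claim}
The set $S(\sigma)=T(\sigma)\cup Q\cup\lambda(W_1)$ is feasible in $\Sigma-X$.
\end{claim}

\begin{claimproof}
Distinct gadgets have disjoint sets of resources, so we treat them separately.

Let $g$ be active. By Claim~\ref{cl:choice}(ii) and the choice of $\sigma(y)$, the requests of $g$ owned by $S(\sigma)$ are those in $Z_g$ and the requests $u_c$ with $c\in R_g\setminus B_g$. The requests in $Z_g\cap X$ have been deleted. We represent each $v\in Z_g\setminus X$ by $\rho(v)$ and each $u_c$ by $c$. These resources are distinct and lie outside $X$.

Now let $g$ be inactive, so that none of its resources has been deleted. The owners of its $q$ port requests in $\Sigma^*$ form a bad set. By Observation~\ref{obs:notbad}, the set $S(\sigma)$ therefore owns at most $q-1$ port requests of $g$. The set $T(\sigma)$ owns no data request, and $Q$ owns at most $d$ data requests of $g$. By Observation~\ref{obs:overlap}, the set $\lambda(W_1)$ owns at most $9q$ data requests of $g$ for each active gadget. In total, $S(\sigma)$ owns at most $d+9dq\le r-1$ data requests of $g$. Lemma~\ref{lem:gadget}(ii) now gives distinct representatives.
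\end{claimproof}

This completes the proof of Lemma~\ref{lem:lower}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Let $s\ge2$ and $d=s(s+2)$. Let $\Pi$ be the program of Lemma~\ref{lem:program}, and put $\Sigma=\Sigma(\Pi)$ and $G_0=G(\Sigma)$.

We first show that $\nu(\Sigma)\le\nu_0$. Suppose that $I$ is feasible and $|I|>\nu_0$. Since $\nu_0\ge q$, Observation~\ref{obs:bad} shows that $I$ is not bad. By Lemma~\ref{lem:upper}, we have $I\subseteq S(\sigma)$ for some solution $\sigma$, and $\sigma$ describes a plan $W$ with bonus $0$. As $I$ is feasible, $|I\cap\lambda(W)|\le\val(W)$. Now \eqref{eq:support} gives $|I|\le|T(\sigma)|+\val(W)=\nu_0$, a contradiction.

Every plan is described with bonus $0$ by some solution. Hence, by Lemma~\ref{lem:lower}, every set $X$ of at most $d$ vertices satisfies
\[
\nu(\Sigma-X)\ge\nu_0+\delta(X)\ge\nu(\Sigma)+\delta(X).
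\]
All these sets are tight by Observation~\ref{obs:tight}. By Lemma~\ref{lem:small}, every set $X$ with $\chi(X)\le s$ is tight in $G_0$.

The graph $G_0$ is not complete. Indeed, the agents $b(1,1),\dots,b(1,q)$ clash pairwise and so form a bad set. By Observation~\ref{obs:bad} there is at least one gadget, and its data requests are non-adjacent to the resources in their lists. Since single vertices are tight, every proper induced subgraph of $G_0$ has smaller chromatic number than $G_0$. It follows that $G_0$ is connected and that $\omega(G_0)<\chi(G_0)$.

For $k\ge\chi(G_0)$, let $G$ be the join of $G_0$ and a complete graph on $k-\chi(G_0)$ vertices. Then $G$ is connected and $\omega(G)<\chi(G)=k$. Every set of vertices of a complete graph is tight, so every set $X$ with $\chi(X)\le s$ is tight in $G$. Taking for $X$ the ends of an edge, we see that $G$ is double-critical.

Finally, let $k=s+t-1$ and suppose that $\chi(X)\ge s$. Choose $X'\subseteq X$ with $\chi(X')=s$. Then $\chi(G-X)\le\chi(G-X')=k-s=t-1$. Thus $G$ is a counterexample to Conjecture~\ref{conj} for the pair $(s,t)$. \qed

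\section{Hardness results}\label{sec:hard}

We use the following criterion of Wagner.

\begin{theorem}[\cite{Wagner}]\label{thm:wagner}
Consider sequences $\Phi_1,\dots,\Phi_{2n}$ of Boolean formulas in which every formula that precedes a satisfiable formula is satisfiable. A language $\mathcal L$ is $\Theta_2^p$-hard if some polynomial-time function maps each such sequence to a word that lies in $\mathcal L$ exactly when the number of satisfiable formulas is odd.
\end{theorem}

As $\Theta_2^p$ is closed under complement, ``odd'' may be replaced by ``even''. We first deal with one pair of formulas.

\begin{lemma}\label{lem:pair}
Given formulas $\Phi$ and $\Psi$, one can compute in polynomial time a graph $G(\Phi,\Psi)$ and an integer $k$ such that the following hold.
\begin{itemize}
\item[(i)] If neither formula is satisfiable, then the chromatic number is $k$ and all sets of at most two vertices are tight.
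\item[(ii)] If both are satisfiable, then the chromatic number is $k-1$ and all sets of at most two vertices are tight.
\item[(iii)] If $\Phi$ is satisfiable and $\Psi$ is not, then some vertex can be deleted without lowering the chromatic number.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d=2$, and let $u_0$ be the data request in position $1$ of the gadget with the lexicographically first name. We modify the program of Lemma~\ref{lem:program} as follows. The bonus $\beta$ becomes a variable with values $0$ and $1$. The coordinates of the name of $u_0$ are stored in $9q+1$ variables, each fixed by a gate, so that $u_0\in W$ is a simple condition for each shape. We add variables for a truth assignment and gates that evaluate $\Phi$ and $\Psi$ on it. If $\beta=1$, we require this assignment to satisfy $\Psi$ when $u_0\in W$, and to satisfy $\Phi$ when $u_0\notin W$. We write $\Pi$ for the resulting program.

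Call a pair $(W,\beta)$ \emph{permitted} if $\beta=0$, or $u_0\in W$ and $\Psi$ is satisfiable, or $u_0\notin W$ and $\Phi$ is satisfiable. Every solution of $\Pi$ describes some permitted pair, and every permitted pair is described by some solution.

The program has $O(|\Phi|+|\Psi|)$ gates, independently of $p$, so we can take $p=O(|\Phi|+|\Psi|)$. There are at most $p^9$ agents and at most $p^{9q+1}$ gadgets, each of constant size. Hence $\Sigma=\Sigma(\Pi)$ can be computed in polynomial time. We put $G(\Phi,\Psi)=G(\Sigma)$ and $k=|R|+|A|-\nu_0$.

Let $\beta^*=1$ if $\Phi$ is satisfiable, and $\beta^*=0$ otherwise. In cases (i) and (ii), no permitted pair has a bonus greater than $\beta^*$. As in Section~\ref{sec:proof}, Lemma~\ref{lem:upper} and \eqref{eq:support} give $\nu(\Sigma)\le\nu_0+\beta^*$. Moreover, $(W,\beta^*)$ is permitted for every plan $W$. Lemma~\ref{lem:lower} therefore gives $\nu(\Sigma-X)\ge\nu_0+\beta^*+\delta(X)$ whenever $|X|\le2$. So all these sets are tight, and the case $X=\varnothing$ shows that $\nu(\Sigma)=\nu_0+\beta^*$. Statements (i) and (ii) now follow from Lemma~\ref{lem:chi}.

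In case (iii), the empty plan is permitted with bonus $1$, so $\nu(\Sigma)\ge\nu_0+1$ by Lemma~\ref{lem:lower}. Let $I$ be feasible in $\Sigma-\{u_0\}$, with $|I|>\nu_0$. Since $u_0$ is a data request, Observation~\ref{obs:bad} shows that $I$ is not bad. By Lemma~\ref{lem:upper}, we have $I\subseteq S(\sigma)$ for a solution $\sigma$, which describes a permitted pair $(W,\beta)$.

If $u_0\notin W$, then $|I\cap\lambda(W)|\le\val(W)$. If $u_0\in W$, then $\beta=0$, and $|I\cap\lambda(W)|\le\val(W)+1$ because $I\setminus\{\lambda(u_0)\}$ is feasible in $\Sigma$. In both cases, \eqref{eq:support} gives $|I|\le\nu_0+1$. Thus $\nu(\Sigma-\{u_0\})\le\nu(\Sigma)$, and by Lemma~\ref{lem:chi} the deletion of $u_0$ does not lower the chromatic number.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Each variant is decided by the chromatic numbers of polynomially many graphs that can be listed in advance. These numbers can be found with non-adaptive colourability queries, so each variant belongs to $\Theta_2^p$.

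For hardness, let $\Phi_1,\dots,\Phi_{2n}$ be as in Theorem~\ref{thm:wagner}. Let $G$ be the join of a single vertex and the graphs $G(\Phi_{2i-1},\Phi_{2i})$ for $i\in[n]$. This graph is connected.

Suppose that the number of satisfiable formulas is even. Then every pair falls under case (i) or (ii) of Lemma~\ref{lem:pair}, so all sets of at most two vertices are tight in $G$. Hence the answers to (a) and (d) are positive. For an edge $e=uv$, we can colour $G-\{u,v\}$ with $\chi(G)-2$ colours and give $u$ and $v$ one new colour. This yields colourings of $G-e$ and $G/e$ with $\chi(G)-1$ colours, so the answers to (b) and (c) are positive too.

Suppose that the number is odd. Then some pair falls under case (iii), so $G$ has a vertex $u$ with $\chi(G-u)=\chi(G)$. Let $e=uv$ be an edge. Both $G-e$ and $G/e$ contain a copy of $G-u$ as a subgraph, and $\chi(G-\{u,v\})\ge\chi(G)-1$. All four answers are therefore negative.

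Finally, the join of $G(\Phi,\Phi)$ and a single vertex is always double-critical. By Lemma~\ref{lem:pair}, its chromatic number determines whether $\Phi$ is satisfiable.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have seen that a graph need not be complete even if every set of bounded chromatic number is an optimal blocker. This refutes the Erd\H{o}s--Lov\'asz Tihany conjecture for every value of $s$, and it leads to the exact complexity of four criticality problems.

Our graphs are enormous, and the construction says nothing about small chromatic numbers. By Theorem~\ref{thm:known}, a non-complete double-critical graph has chromatic number at least six. What is the smallest possible value? The construction also requires $t$ to be much larger than $s$, and so leaves the case $s=t$ of Conjecture~\ref{conj} open for $s\ge4$.

Some restriction on $X$ is needed in Theorem~\ref{thm:main}, since a maximal clique $X$ of a non-complete graph is never tight. Otherwise some optimal colouring would use a separate colour for each vertex of $X$. Every vertex of another colour class has a non-neighbour in $X$ and could take its colour, so one colour would be saved.

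Two further questions continue the classification programme of \cite{GMR,PPR}. For which graphs $H$ is every $H$-free double-critical graph complete? And is it $\Theta_2^p$-complete to decide whether every edge contraction lowers the domination number, or the total domination number?

\end{document}
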